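# Polynomially many generators for $[\mathrm{IA}_n,\mathrm{IA}_n]$ and the Johnson kernel

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the minimal number of generators of $[\mathrm{IA}_n,\mathrm{IA}_n]$ has order exactly $n^5$, and that the Johnson kernel has a generating set of size polynomial in the genus. This answers questions of Ershov and Franz. We also prove that all terms of the lower central series and Johnson filtrations of both Torelli groups are finitely generated in every rank or genus $n\ge4$.

## 1. Introduction

Let $d(G)$ denote the minimal number of generators of $G$. Let $\mathcal I_n^b\supset\mathcal K_n^b$ be the Torelli group and the Johnson kernel of a surface of genus $n$ with $b\le1$ boundary components.

**Previous results.** Ershov–He [EH] and Church–Ershov–Putman [CEP] proved that $[\mathrm{IA}_n,\mathrm{IA}_n]$, $[\mathcal I_n^b,\mathcal I_n^b]$ and $\mathcal K_n^b$ are finitely generated for $n\ge4$. Ershov and Franz [EF, Theorem 1.1] made this effective. If $n\ge8$ and $s_1,\dots,s_N$ are the $N=n\binom n2$ Magnus generators, then $[\mathrm{IA}_n,\mathrm{IA}_n]$ is generated by the elements
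$$[s_i,s_j]^{s_i^{a_i}\cdots s_N^{a_N}},\qquad i<j,\quad |a_m|<5\cdot10^{12},\tag{1.1}$$
written in their notation. They show that at most $8n^2$ nonzero exponents are needed, and they prove an analogue of (1.1) for $\mathcal K_n^1$.

These sets have size at least exponential in $n^2$. In [EF, §1.4] they ask whether $\sum|a_m|$ can be bounded by an absolute constant, which would give polynomial size. Minahan and Putman [MP, §4] still list a generating set of reasonable size for $\mathcal K_n^1$ as an open problem.

For $k\ge3$, [CEP] proves finite generation of $\gamma_k\mathrm{IA}_n$ for $n\ge4k-3$, of $\gamma_k\mathcal I_n^b$ for $n\ge2k-1$, and of the $k$th Johnson subgroup of $\mathrm{IA}_n$ for $n\ge2k+3$.

**New results.** For a subset $I$ of the basis of $F_n$, let $K_I$ be the commutator subgroup of the IA-group of the free factor $F(I)$.

**Theorem A.** *Let $n\ge24$ and fix a set $\Lambda_0$ of 23 basis elements. Then $[\mathrm{IA}_n,\mathrm{IA}_n]$ is generated by the subgroups $K_I$ with $|I|=14$ and $|I\setminus\Lambda_0|\le5$. For $n\ge28$,*
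$$\binom n5\le d([\mathrm{IA}_n,\mathrm{IA}_n])\le d([\mathrm{IA}_{28},\mathrm{IA}_{28}])\binom n5 .$$

Applying (1.1) in each $K_I$ gives an explicit generating set of the optimal order $n^5$. Since $23\binom{23}2=5819$, it also follows that one may impose $\sum|a_m|<3\cdot10^{16}$ in (1.1) for all $n\ge8$.

**Theorem B.** *There is an absolute constant $D$ such that, for $n\ge4$, the group $\mathcal K_n^1$ is generated by the Johnson kernels of the standard subsurfaces $\Sigma_I$ carrying at most $D$ of the $n$ handles. Hence $\mathcal K_n^b$ is generated by $O(n^D)$ separating Dehn twists. Moreover, in [EF, Theorem 1.2(2)] one may impose $\sum|a_m|\le D$.*

**Theorem C.** *If $G$ and $[G,G]$ are finitely generated, then $\gamma_kG$ is finitely generated for every $k$. Consequently, for all $n\ge4$ and all $k$, every subgroup of $\mathrm{IA}_n$ or $\mathcal I_n^b$ containing the $k$th term of its lower central series is finitely generated. This includes every term of the Johnson filtrations.*

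I do not compute $D$, and I do not obtain polynomial bounds for $k\ge3$. The recent preprint [FP] also studies finiteness properties over nilpotent quotients. I have not compared it in full with the first sentence of Theorem C, so an overlap there is possible. Theorems A and B do not use Theorem C.

The path-shortening arguments descend from the proof of the Bieri–Neumann–Strebel criterion, as presented in [EF]. Section 3 is modelled on the Stein–Tits–Vaserstein generators of relative elementary matrix groups.

From now on ${}^ab=aba^{-1}$ and $[a,b]=aba^{-1}b^{-1}$. Automorphisms are composed as functions.

## 2. Radius

Let $G=\langle S\rangle$ and let $\theta:G\to\mathbb Z^N$ be a homomorphism such that $\theta(S)\setminus\{0\}$ is the standard basis. Write $|v|$ for the $\ell^1$-norm. The *radius* of an $S$-word is the maximum of $|\theta(u)|$ over its prefixes $u$. Let $\operatorname{rad}(g)$ be the least radius of a word representing $g$. The sets
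$$N(R)=\{g\in\ker\theta:\operatorname{rad}(g)\le R\}$$
are subgroups with union $\ker\theta$. A *geodesic* for $v$ is a word of length $|v|$ with image $v$.

**Lemma 2.1.** *Let $R\ge2$. For each $v$ with $|v|<R$ and each word $c$ of length at most 4 with $\theta(c)=0$, choose a word $w_{v,c}$ with image $v$ and radius less than $R$. Then $N(R)$ lies in the group generated by $N(R-1)$ and the elements ${}^{w_{v,c}}c$. If $\theta$ maps $S$ bijectively to the basis, one needs only $|v|=R-2$ and $c=[x,y]$ with $x,y\in S^{\pm1}$.*

*Proof.* Take a closed word of radius $R$. Each visit to the sphere of radius $R$ is a subword $s_1y_1\cdots y_ls_2$, where $\theta(y_i)=0$, the letter $s_1$ raises the norm and $s_2$ lowers it. Rewrite this subword as $\prod_i(s_1y_is_1^{-1})\cdot s_1s_2$.

If $\theta(s_1s_2)\neq0$, then $s_1$ and $s_2$ change different coordinates. In that case replace $s_1s_2$ by $s_2[s_2^{-1},s_1]s_1$, in which the commutator starts at norm $R-2$.

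We obtain a closed word of radius less than $R$ with short closed words $c$ inserted after certain prefixes $u$. So the original element is a product of conjugates ${}^uc$ and an element of $N(R-1)$. Finally, $uw_{\theta(u),c}^{-1}\in N(R-1)$. ∎

## 3. Proof of Theorem A

Let $F$ be free on a finite set of letters, and put $K=[\mathrm{IA},\mathrm{IA}]$. By Andreadakis and Bachmuth, $K$ is the kernel of $\operatorname{Aut}F\to\operatorname{Aut}(F/\gamma_3F)$; see [CEP, §1.1]. In particular, $K_I=K\cap\operatorname{Aut}F(I)$.

For a letter or inverse letter $z$, let $F^z$ be generated by the other letters. A word *omits* $z$ if it lies in $F^z$. An automorphism *omits* $z$ if it fixes $z$ and preserves $F^z$. For $u\in F^z$ define
$$M_z(u):z\mapsto zu,\qquad C_z(u)=M_z(u)M_{z^{-1}}(u):z\mapsto u^{-1}zu,$$
with the other letters fixed. Both are homomorphisms in $u$. For a set $Q$ of letters omitted by $u$, put $C_Q(u)=\prod_{q\in Q}C_q(u)$.

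Let $E_z$ be the group of automorphisms $z\mapsto uzu'$ with $u,u'\in F^z$, and let $\mathcal E_z=E_z\cap K$. The group $\mathcal E_z$ is normal in $E_z$ and is generated by $C_z(\gamma_2F^z)$ and $M_z(\gamma_3F^z)$.

If $\varphi$ omits $z$, then ${}^\varphi M_z(u)=M_z(\varphi u)$. Thus $\varphi$ normalizes $E_z$ and $\mathcal E_z$. If also $\varphi\in K$, then $[\varphi,E_z]\subset\mathcal E_z$. We use these facts throughout.

### 3.1. The groups $\mathcal E_z$

**Lemma 3.1.** *Let $P$ be a set of at least four letters. Then $\langle\mathcal E_z:z\in P\rangle$ is generated by those $C_z(u)$ and $M_z(r)$, with $z\in P$, $u\in\gamma_2F^z$ and $r\in\gamma_3F^z$, in which $u$ or $r$ involves at most four letters outside $P$.*

*Proof.* Let $L$ be the group they generate. For $z\in P$ put
$$Z_z=\{r\in\gamma_3F^z:M_z(r),C_z(r)\in L\}.$$
Let $Y_z$ be generated by $Z_z$ and all commutators of two letters or inverse letters of $F^z$. Then $Z_z$ is normal in $Y_z$, and the quotient is abelian and generated by the basic commutators $[x,y]$. These form a basis of $\gamma_2F^z/\gamma_3F^z$, so $Y_z\cap\gamma_3F^z=Z_z$. It therefore suffices to prove $Y_z=\gamma_2F^z$.

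Define $N_z(R)$ using the abelianization of $F^z$. We prove $N_z(R)\subset Y_z$ for all $z\in P$ by induction on $R$, starting from $N_z(1)=1$. By Lemma 2.1 it suffices to treat ${}^wc$, where $c=[x,y]$ and $w$ is a geodesic of length $R-2$ whose letters we may reorder.

Choose $p\in P\setminus\{z\}$ not occurring in $c$, and write $w=p^mw'$ with $w'$ omitting $p$. If $w'$ has length at most 2, then $[w,c]\in Z_z$ and we are done.

Otherwise write $w'=abdw''$, where $a,b,d$ are letters or inverse letters. Put $u={}^{w''}c$ and $r=[d,u]$. Then $r$ omits $p$ and $z$, lies in $\gamma_3$, and has radius at most $R-2-|m|$. By induction $r\in Z_p$. Hence the automorphism $\varphi:p\mapsto rp$ lies in $L$. It omits $z$, so it preserves $Z_z$.

Apply $\varphi$ to
$$W={}^{p^m}[a,[b,p]]=p^m\,abpb^{-1}p^{-1}a^{-1}pbp^{-1}b^{-1}\,p^{-m}\in Z_z .$$
The element $\varphi(W)W^{-1}\in Z_z$ is a product of conjugates ${}^gr^{\pm1}$, one for each occurrence of $p^{\pm1}$. Here $g$ is the prefix preceding that $p$, or ending with that $p^{-1}$.

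Exactly one of these prefixes is $p^mab$. All the others have abelianized norm at most $|m|+1$, and the corresponding conjugates lie in $N_z(R-1)\subset Y_z$. Hence
$${}^{p^mab}r={}^wc\cdot({}^{p^mab}u)^{-1}\in Y_z.$$
Since ${}^{p^mab}u\in N_z(R-1)$, we get ${}^wc\in Y_z$. ∎

**Lemma 3.2.** *If there are at least three letters, the normal closure $E$ of the groups $\mathcal E_z$ in $\operatorname{Aut}F$ equals $K$.*

*Proof.* Work modulo $E$. By Magnus's theorem, IA is generated by the $C_x(a)$ and $M_y([a,x])$, with distinct letters. We must show that they commute. First note:

(i) An element $s\in E_y\cap\mathrm{IA}$ commutes with every $t\in\mathrm{IA}$ that lies in $E_y$ or omits $y$, since $[t,s]\in\mathcal E_y$.

By (i), $C_x(a)$ centralizes $\mathrm{IA}(F^a)$. So do its conjugates under $\operatorname{Aut}F^a$. Since $M_y([a,x])=[C_x(a)^{-1},M_y(x)]$, we get:

(ii) Both $C_x(a)$ and $M_y([a,x])$ centralize $\mathrm{IA}(F^a)$.

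Now $C_x(a)$ commutes with $M_a([b,x])^{\pm1}$ by (ii), applied to the letter $b$. By (i) it commutes with all remaining generators, except possibly $s=C_a(x)$.

Choose $b\ne a,x$. By (ii), $C_x(b)$ commutes with $s$. Conjugating by $M_b(a)$ shows that $C_x(b)C_x(a)$ commutes with $M_b([a,x^{-1}])s$. Modulo $E$ we have $M_b([a,x^{-1}])=M_b([a,x])^{-1}$. This element commutes with $C_x(b)$ by (ii) and with $C_x(a)$ by (i). Hence $C_x(a)$ commutes with $s$.

So every $C_x(a)$ is central in $\mathrm{IA}/E$. The centre is invariant under $\operatorname{Aut}F$, so it also contains every $M_y([a,x])$. ∎

### 3.2. Nine spare letters

**Proposition 3.3.** *Let the set of letters be $X\sqcup\Lambda$, with $|X|\ge3$ and $|\Lambda|=9$. Then*
$$K_X\subset H:=\langle K_{I\cup\Lambda}:I\subset X,\ |I|\le5\rangle .$$

*Proof.* Write $\Lambda=P\sqcup Q$, with $|P|=4$ and $Q=\{q_1,\dots,q_5\}$. Fix $p\in P$ and put $\mathbf q=q_1\cdots q_5$.

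Given a word $\omega$ omitting $Q$, define $\nu_q\in E_q$ by $q\mapsto\omega\mathbf q$ for each $q\in Q$. Every generator $\mu\in\mathcal E_p$ from Lemma 3.1 omits some $q\in Q$, and then $\mu^{-1}\cdot{}^{\nu_q}\mu\in\mathcal E_q$. Therefore
$$\mathcal E_p\subset\big\langle\,\mathcal E_{p'},\ \mathcal E_q,\ {}^{\nu_q}\mathcal E_p\ :\ p'\in P\setminus\{p\},\ q\in Q\,\big\rangle.\tag{3.1}$$

**Step 1.** Fix $x\in X$, and put $J=\Lambda\cup\{x\}$ and $H_x=\langle K_{I\cup J}:|I|\le4\rangle\subset H$. The group $H_x$ is normalized by $\operatorname{Aut}F(J)$. By Lemma 3.1 it contains $\mathcal E_z$ for all $z\in J$. We claim that
$${}^{M_x({}^wp)}\mathcal E_p\subset H_x\qquad\text{for all }w\in F(X\setminus\{x\}).\tag{3.2}$$
For a given $w$, the claim implies all its variants under signed permutations of $J$.

Suppose $w$ has length at most one, and use the generators of Lemma 3.1. The groups $\mathcal E_{p'}$ are normalized by $M_x({}^wp)$. If a generator $\mu\in\mathcal E_p$ omits $x$, its conjugate lies in $\mu\mathcal E_x$. Otherwise $\mu$ involves at most three letters outside $J$, so its conjugate involves at most four. This proves (3.2) in this case.

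Now assume (3.2) for $w_1$ and $w_2$, and put $w=w_1w_2$. Take $\omega={}^{w_2}p$ in (3.1), and let
$$\varphi=M_x\big({}^{w_1}(\omega\mathbf q)\big)=M_x({}^wp)\,M_x({}^{w_1}\mathbf q)=M_x({}^{w_1\omega}\mathbf q)\,M_x({}^wp).$$
By the first factorization, ${}^\varphi\mathcal E_p$ is the group in (3.2). We conjugate the groups on the right of (3.1) by $\varphi$. Let $\lambda_q\in\operatorname{Aut}F(\Lambda)$ be the map $q\mapsto\mathbf q$.

* The element $\varphi$ normalizes $\mathcal E_{p'}$.
* We have $\varphi\nu_q=\nu_qM_x({}^{w_1}q)$ and $\nu_q=\lambda_qM_{q^{-1}}({}^{w_2}p^{-1})$. So ${}^{\varphi\nu_q}\mathcal E_p={}^{\nu_q}\mathcal E_p\subset H_x$, by the claim for $w_2$.
* Put $C=C_Q(\omega^{-1})$. Both $C$ and $\lambda_q$ normalize $\mathcal E_q$, so the second factorization gives
$${}^\varphi\mathcal E_q={}^{C\lambda_q}\big({}^{M_x({}^{w_1}q)}\mathcal E_q\big).$$
The inner group lies in $H_x$ by the claim for $w_1$. Also $C=C_Q(\omega^{-1}p)\,C_Q(p^{-1})$ normalizes $H_x$, because its first factor lies in $H_x$ and its second in $\operatorname{Aut}F(J)$.

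This proves (3.2).

**Step 2.** Let $T$ be generated by the two commuting groups $\operatorname{Aut}F(\Lambda)$ and $C_\Lambda(F(X))$. For $x\in X^{\pm1}$ put $A_x={}^{M_x(p)}\mathcal E_p$. Let $\Omega$ be generated by the $T$-conjugates of $\mathcal E_p$ and of the $A_x$ with $x\in X$. We show that $\Omega\subset H$.

The group $\operatorname{Aut}F(\Lambda)$ normalizes $H$, and each $C_\Lambda(w)$ normalizes $\mathcal E_p$. So it suffices to treat ${}^{C_\Lambda(w)}A_x$. Write $w=ux^mw'$ with $u\in\gamma_2F(X)$ and $w'$ omitting $x$. Then ${}^{C_\Lambda(w')}A_x\subset H_x$ by (3.2). Finally, $C_\Lambda(x^m)\in\operatorname{Aut}F(J)$ and $C_\Lambda(u)\in H_x$.

**Step 3.** We show that $\operatorname{Aut}F(X)$ normalizes $\Omega$. It normalizes $T$ and $\mathcal E_p$. The identity
$${}^{C_\Lambda(x)}M_x(p)=C_{\Lambda\setminus\{p\}}(p^{-1})\,M_{x^{-1}}(p^{-1})$$
shows that $A_x$ and $A_{x^{-1}}$ are $T$-conjugate. So signed permutations of $X$ normalize $\Omega$.

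It remains to consider a Nielsen move $e=M_x(y)$. It normalizes $A_{x^{-1}}$, and also $A_z$ for letters $z\ne x,y$. So we need only show ${}^eA_{y^{-1}}\subset\Omega$. Since ${}^eM_{y^{-1}}(p)=M_x(p)M_{y^{-1}}(p)$, we have
$${}^eA_{y^{-1}}={}^\varphi\mathcal E_p,\qquad\text{where }\varphi=M_x(p)M_{y^{-1}}(p\mathbf q).$$
Use (3.1) with $\omega=p$, so that $\nu_q\in T$. The element $\varphi$ normalizes $\mathcal E_{p'}\subset\Omega$. Moreover $\varphi\nu_q=\nu_qM_x(p)M_{y^{-1}}(q)$, and the last two factors commute. Hence
$${}^{\varphi\nu_q}\mathcal E_p={}^{\nu_q}A_x,\qquad {}^\varphi\mathcal E_q={}^{\varphi\nu_q}\mathcal E_q={}^{\nu_qM_{y^{-1}}(q)}\mathcal E_q .$$
These are $T$-conjugates of $A_x$ and $A_{y^{-1}}$, as required.

**Step 4.** The product $M_p(x)M_x(p^{-1})M_{p^{-1}}(x^{-1})$ sends $p\mapsto x$ and $x\mapsto p^{-1}$, so it conjugates $\mathcal E_p$ to $\mathcal E_x$. Thus
$${}^{M_p(x)^{-1}}\mathcal E_x={}^{M_x(p^{-1})}\mathcal E_p\subset\Omega .$$
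If $\mu\in\mathcal E_x$ omits $p$, then ${}^{M_p(x)^{-1}}\mu\in\mathcal E_p\mu$, so $\mu\in\Omega$. Step 3 and Lemma 3.2 for $F(X)$ now give $K_X\subset\Omega\subset H$. ∎

### 3.3. Conclusion

Let $n\ge24$ and $H'=\langle K_I:|I|=14\rangle$. If $|X|=15$, there are nine spare letters, so $K_X\subset H'$ by Proposition 3.3. A Nielsen move either centralizes $K_I$ or conjugates it into some $K_X$ with $|X|=15$. Signed permutations permute the $K_I$. So $H'$ is normal in $\operatorname{Aut}F_n$. It contains the commutators of the Magnus generators, hence $H'=K$.

Every 14-element set $X$ is disjoint from some 9-element set $\Lambda\subset\Lambda_0$. A second application of Proposition 3.3 gives the generation statement. Each subgroup used lies in some $K_{\Lambda_0\cup I}$ with $|I|=5$, which gives the upper bound.

The image of $K$ in $\operatorname{Aut}(F_n/\gamma_5F_n)$ is abelian. In it, the $\binom n5$ elements $M_{x_i}([[[x_j,x_k],x_l],x_m])$ with $i<j<k<l<m$ are linearly independent, as one sees from multidegrees in $\gamma_4/\gamma_5$. This gives the lower bound. ∎

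## 4. Proof of Theorem B

### 4.1. Set-up

Let $n\ge4$. We use the following standard facts; see [EF, §4] and [FM].

Let $\pi$ be free on $\alpha_1,\beta_1,\dots,\alpha_n,\beta_n$, and put $\delta_i=[\alpha_i,\beta_i]$. The group $\mathrm{Mod}=\mathrm{Mod}(\Sigma_n^1)$ is the stabilizer of $\delta_1\cdots\delta_n$ in $\operatorname{Aut}\pi$. The curve $\delta_i$ bounds the $i$th handle $U_i$.

Put $G=\mathcal I_n^1$, $K=\mathcal K_n^1$ and $\omega_i=[\alpha_i]\wedge[\beta_i]$. The Johnson homomorphism $\tau:G\to\bigwedge^3\pi^{\rm ab}$ is onto, with kernel $K$.

For $I\subset[n]=\{1,\dots,n\}$, the standard subsurface $\Sigma_I$ carries the handles in $I$ and has boundary $\prod_{i\in I}\delta_i$. It defines subgroups $\mathrm{Mod}_I\supset G_I\supset K_I$. We identify such subgroups through order-preserving relabelling. If $I$ is an interval disjoint from $J$, then $\mathrm{Mod}_I$ and $\mathrm{Mod}_J$ commute.

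The generating set of [EF], which rests on work of Putman and Church–Putman, is $S=\bigcup_{|I|=3}S_I$. Here the $S_I$ are copies of one finite generating set of $G_{[3]}$, and $\tau(S_I)$ consists of $0$ and the basis wedges supported in $I$. We take radii with respect to $S$ and $\tau$. All bounds below are independent of $n$.

Put $H_d=\langle K_I:|I|\le d\rangle$. Since $\mathcal K_d^1$ is finitely generated for $d\ge4$, **for fixed $d$ the elements of $H_d$ have bounded radius.**

**Braids.** The braid group acts by $\sigma_i:y_i\mapsto{}^{\delta_i}y_{i+1},\ y_{i+1}\mapsto y_i$, for $y=\alpha,\beta$. Every order-preserving relabelling is induced by a braid. The standard generators of the pure braid group lie in the groups $K_{\{i,j\}}$, so all pure braids lie in $H_2$.

For given $k$, every braid can be written $b_0b_1b_2b_3$, where $b_0$ is pure, $b_1$ relabels $[k]$ in order, $b_2$ is one of $k!$ fixed braids on $[k]$, and $b_3$ is a braid on the other handles. Hence braids normalize $H_d$ for $d\ge2$. For the same reason, a braid conjugate of $s\in S$ is a pure braid conjugate of a word of bounded length.

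**Pushing.** For a subsurface $W$ with one boundary component, let $\mathcal P(W)$ be the group of mapping classes supported outside $W$ that become trivial when $W$ is replaced by a disc. Suppose $W$ has genus $l$ and contains $l$ disjoint one-holed tori. Then $\mathcal P(W)$ lies in the group generated by their pushing groups, by iterating the Birman exact sequence.

An element $f\in\mathcal P(U_h)$ acts on $\alpha_h,\beta_h$ by $z\mapsto c^{-1}zc$. Let $\pi^h$ be the quotient of $\pi$ by $\alpha_h,\beta_h$. By the Birman sequence, $f\mapsto c$ is a surjection $\mathcal P(U_h)\to\pi^h$ with central kernel $\langle T_{\delta_h}\rangle\subset H_1$. Write $\mathrm{Push}_h(u)$ for a preimage of $u$. Then $\tau(\mathrm{Push}_h(u))=\pm\omega_h\wedge[u]$.

If $f$ sends $(\alpha_h,\beta_h)$ to $(\alpha_j,\beta_j)$, then ${}^f\mathrm{Push}_h(u)=\mathrm{Push}_j(fu)$. The same description applies to pushing $\Sigma_{[l]}$.

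**Tame families.** For $f\in\mathrm{Mod}$ put $\rho(f)=\max_{s\in S^{\pm1}}\operatorname{rad}({}^fs)$. Substituting letter by letter gives
$$\operatorname{rad}({}^fg)\le\rho(f)(\operatorname{rad}g+1),\qquad \operatorname{rad}({}^tg)\le\operatorname{rad}g+\rho(t)\quad(t\in G).\tag{4.1}$$
Call a family of mapping classes *tame* if $\rho$ is bounded on it. A product of two tame families is tame. The following families and their inverses are tame:

1. Braids, by the discussion above.
2. Elements of $G$ of bounded radius.
3. Elements $t\in G_I$ with $|I|=3$, because $[t,s]\in H_6$.
4. *Diagonal elements*, meaning products of copies of one fixed mapping class placed on disjoint intervals of handles. All but three of the factors commute with a given $s$.

### 4.2. Two generating sets

**Lemma 4.1.** *Let $g\ge4$.*

*(a) If $e$ is a nonseparating simple based loop, then $\mathcal I_g^1$ is generated by elements $s$ for which $s(e)e^{-1}$ is trivial or a separating simple loop.*

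*(b) $\mathcal I_g^1$ is generated by $\mathcal P(U_1)$ and the $\mathrm{Mod}_{[2,g]}$-conjugates of $\mathcal P(U_g)$.*

*Proof.* Johnson [J] proved that $\mathcal I_g^1$ is generated by the odd subchain maps of two chains, $(c_1,\dots,c_{2g})$ and $(c_\beta,c_5,\dots,c_{2g})$. Here $c_\beta$ lies in a neighbourhood of $c_1\cup\dots\cup c_4$. The curves of a subchain are sums of consecutive blocks of the chain. Its map is $T_xT_y^{-1}$, where $x\cup y$ bounds a neighbourhood $Y$ of the subchain.

(a) By change of coordinates, take $e$ to be an arc meeting $c_{2g}$ once and missing all other curves of both chains. Then $e$ either misses $Y$ or crosses it in one arc from $x$ to $y$. In the second case $s(e)e^{-1}$ is the boundary of $Y$ cut along that arc, joined to the base point along $e$. This is a separating simple loop.

(b) Let $G^*$ be the subgroup generated by the stated groups. Since $\mathrm{Mod}(\Sigma\setminus U_1)=\mathcal P(U_1)\mathrm{Mod}_{[2,g]}$, it contains $\mathcal P(U)$ for every one-holed torus $U$ disjoint from $U_1$.

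Cap off the boundary. The kernel of $\mathcal I_g^1\to\mathcal I_g$ is generated by the boundary twist and the pushes of the cap along the $\alpha_i,\beta_i$. The boundary twist is a framed pure braid of the handles. A push along $\alpha_i$ or $\beta_i$ is a bounding pair map that pushes a subsurface carrying the other $g-1$ handles. So this kernel lies in $G^*$.

Pushes of $U_1$, or of a one-holed torus disjoint from it, lift from the closed surface to $G^*$. It therefore suffices to show that, in the closed surface, each subchain map pushes a subsurface that contains $U_1$ or is disjoint from it.

Choose coordinates so that $U_1$ is a neighbourhood of $c_{2g-1}\cup c_{2g}$. A neighbourhood of either chain is a double cover of a disc, branched over points on a line. The handle $U_1$ covers a disc $\Delta$ around the last three points. The pair $x\cup y$ covers a curve running above an even set of the points and below the others. This curve meets $\Delta$ in one arc.

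If the arc does not separate the three points, isotope it off $\Delta$. Then one side of $x\cup y$ contains $U_1$, and we remove from that side a band joining $x$ to $y$ and missing $U_1$. Otherwise one part of $\Delta$ contains exactly one branch point. Its preimage is a band joining $x$ to $y$, and we remove this band from the side containing it.

In both cases we obtain a subsurface $W$ with one boundary component, containing $U_1$ or disjoint from it, such that $T_xT_y^{-1}\in\mathcal P(W)$. ∎

### 4.3. Long pushes of bounded radius

Put $x_i=\beta_i^{-1}$ and $X_P=\prod_{i\in P}x_i$, in increasing order. Cutting the handles along the $\beta_i$ shows that $X_P$ is a simple loop. Call a word *$c$-thin* if the homology class of each prefix is within $\ell^1$-distance $c$ of some $[X_P]$.

**Lemma 4.2.** *For fixed $c$, the elements $\mathrm{Push}_h(u)$, with $u$ a null-homologous $c$-thin word, have bounded radius. The same holds if thinness is defined using the classes $-[X_P]$.*

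*Proof.* The second statement follows from the first by conjugating by a diagonal element acting as $-1$ on the homology of each handle other than $U_h$. After conjugating by a braid, we may assume $h=n$. Put
$$Z=\{u\in\gamma_2\pi^n:\mathrm{Push}_n(u)\in H_4\}.$$
This subgroup contains all null-homologous words in at most three handles. It is invariant under braids on $[n-1]$ and under $H_4\cap\mathrm{Mod}_{[n-1]}$.

**Step 1.** A *genus-one loop* of $\Sigma_I$ means an element of the $\mathrm{Mod}_I$-orbit of $\delta_j$, for $j\in I$. If $u$ is such a loop and $i<\min I$, then ${}^{x_i}u$ is a genus-one loop of $\Sigma_{I\cup\{i\}}$. Indeed, we may assume $u=\delta_j$, and a twist about $x_i\delta_j$ sends $\delta_j$ to ${}^{x_i}\delta_j$.

We claim that ${}^{X_P}u_0\in Z$ whenever $u_0$ is a genus-one loop of $\Sigma_I$, $|I|\le2$, and $P$ lies to the left of $I\subset[n-1]$. This is clear for $|P|\le1$. Otherwise write $X_P=x_ix_jX'$ and $u={}^{X'}u_0$. By induction, $u$, ${}^{x_i}u$ and ${}^{x_j}u$ lie in $Z$.

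Conjugate $\sigma_j^{-2}$ by an element of $\mathrm{Mod}_{[j+1,n-1]}$ taking $\delta_{j+1}$ to $u$. The result is an element $\varphi=\mathrm{Push}_j(u)\in\mathrm{Mod}_{[n-1]}$ that fixes $x_i$ and sends $x_j$ to $u^{-1}x_ju$. Since $u\in Z$ and braids normalize $H_4$, we have $\varphi\in H_4$. Therefore $Z$ contains
$$\varphi([x_j,x_i])=u^{-1}\cdot{}^{x_j}u\cdot[x_j,x_i]\cdot{}^{x_ix_j}u^{-1}\cdot{}^{x_i}u .$$
Hence ${}^{x_ix_j}u\in Z$, proving the claim.

**Step 2.** Write $w\approx w'$ if $w,w'$ are homologous and $\mathrm{Push}_n(ww'^{-1})$ has bounded radius. We use this relation only a bounded number of times. It is preserved by braids, by arbitrary right multiplication, and by left multiplication by words of bounded length. We claim that
$$X_Py\approx yX_P\qquad\text{for }y\in\{\alpha_j^{\pm1},\beta_j^{\pm1}\},\ j\notin P.\tag{4.2}$$
Multiplying on both sides by $y^{-1}$ passes from $y$ to $y^{-1}$. So assume $y\in\{\alpha_j,x_j\}$.

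First suppose $j$ lies to the right of $P$. For $i<j$, a twist about $x_i\alpha_j$ sends $\delta_i$ to $\delta_i[\alpha_j,x_i]$. The mapping class $\alpha_j\mapsto x_j,\ \beta_j\mapsto{}^{\beta_j}\alpha_j$ transfers this to $y=x_j$. So $[x_i,y]$ is a quotient of two genus-one loops of $\Sigma_{\{i,j\}}$. Now $[X_P,y]$ is a product of the elements ${}^{X_{P\cap[i-1]}}[x_i,y]$ for $i\in P$, so it lies in $Z$ by Step 1.

For general $j$, apply $\sigma_{n-2}^{-1}\cdots\sigma_j^{-1}$. It sends $y$ to the corresponding letter $y'$ of handle $n-1$. It sends $X_P$ to $X_1\delta^{-1}X_2\delta$, where $\delta=\delta_{n-1}$ and $X=X_1X_2$ is an increasing product of letters $x_i$ with $i<n-1$. This image equals $zX$, where $z={}^{X_1}\delta^{-1}\cdot{}^X\delta\in Z$. Then $zXy'\approx Xy'\approx y'X\approx y'zX$, proving (4.2).

**Step 3.** Let $v$ be the class of a prefix of $u$. Let $P(v)$ be the set of $i$ for which the $i$th handle component of $v$ equals $[x_i]$. Represent $v$ by a word $w_v=w'X_{P(v)}$ with $w'$ of length at most $2c$, taking $w_0=1$.

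Then $u$ is a product of elements $w_vy\,w_{v+[y]}^{-1}$, with $y$ a letter or inverse letter of some handle $j$. Put $Q=P(v)\setminus\{j\}$. By (4.2) we have $X_{Q\cup\{j\}}\approx x_jX_Q$, and then
$$w_vy\approx w_1X_Q,\qquad w_{v+[y]}\approx w_2X_Q,$$
where $w_1,w_2$ are homologous words of bounded length. So $w_vy\approx w_{v+[y]}$. Since each $N(R)$ is a group, the lemma follows. ∎

**Lemma 4.3.** *There are elements $t_m,t'_m\in G_{[m+1]}$, forming tame families for $m\ge4$ and $n\ge m+4$, such that*
$$\tau(t_m)=\pm\,\omega_{m+1}\wedge\sum_{i\le m}[x_i],\qquad\tau(t'_m)=\pm[\alpha_{m+1}]\wedge\sum_{i\le m}\omega_i .$$

*Proof.* **The first family.** Take $t_m=\mathrm{Push}_{m+1}(X_{[m]})$, and let $s\in S_I$. Choose a braid $b$ as follows. First relabel a four-element set containing $I\cup\{m+1\}$ as $J=[n-3,n]$. Then move the image of handle $m+1$ to position $h=n-3$ within $J$. The element ${}^bs$ lies in a fixed finite subset of $G_J\cong\mathcal I_4^1$.

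The conjugate ${}^bt_m$ pushes $U_h$ along a product of distinct $x_i$, interspersed with words in the $\delta_i$. This loop equals $uwX_P$, where $P\subset[h-1]$, $w$ has length at most 3, and $u$ is 2-thin and null-homologous. By Lemma 4.2, ${}^bt_m$ is an element of bounded radius times $t=\mathrm{Push}_h(X_P)$.

We may take $t=(T_{X_P\delta_h}T_{X_P}^{-1})^{\pm1}$. It sends each letter $z$ of handle $h$ to $(X_P\delta_h)^{-1}zX_P\delta_h$ and fixes the later handles. It remains to bound $\operatorname{rad}({}^ts')$ for each fixed generator $s'$ of $G_J$ from Lemma 4.1(b).

* If $s'=\mathrm{Push}_h(y)$, then $[t,s']=\mathrm{Push}_h([X_P,y])$, and Lemma 4.2 applies.
* Suppose $s'={}^fs_0$, with $f\in\mathrm{Mod}_{[h+1,n]}$ and $s_0=\mathrm{Push}_n(y)$. The fixed element $f$ is tame and commutes with $t$. Also $[t,s_0]=\mathrm{Push}_n(t(y)y^{-1})$, and the second statement of Lemma 4.2 applies.

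**The second family.** Take $t'_m=T_{\delta_1\cdots\delta_m\alpha_{m+1}}T_{\alpha_{m+1}}^{-1}$. It commutes with the braids on $[m]$ and on $[m+2,n]$. So it suffices to treat $s\in S_I$ with $I\subset J=[m-2,m+4]$.

Put $e=\delta_{m-2}\delta_{m-1}\delta_m\alpha_{m+1}$. Then $t'_m=t\cdot T_eT_{\alpha_{m+1}}^{-1}$, where $t$ pushes $\Sigma_{[m-3]}$ along $e^\varepsilon$ for a fixed sign $\varepsilon$. The second factor is a fixed element of $G_J\cong\mathcal I_7^1$. So it suffices to bound $\operatorname{rad}[s',t]$ for each fixed generator $s'$ of $G_J$ given by Lemma 4.1(a) for $e^\varepsilon$.

This commutator pushes $\Sigma_{[m-3]}$ along $s'(e^\varepsilon)e^{-\varepsilon}$. That loop is trivial or equals $f(\delta_{m-2}\cdots\delta_l)^{\pm1}$ for a fixed $f\in\mathrm{Mod}_J$. Hence $f^{-1}[s',t]f$ is a product of pure braids and twists $T_{\delta_i}^{\pm1}$, and so lies in $H_2$. Since $f$ is tame, we are done. ∎

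### 4.4. Sunflowers

**Lemma 4.4.** *There is an absolute constant $A$ with the following property. For each $m\ge4$ there is $R_m$ such that, if $n\ge m+4$ and $|v|\ge R_m$, then $v=\tau(t)+v'$ for some $t\in G$ with*
$$|\tau(t)|=m,\qquad|v'|=|v|-m,\qquad\rho(t)\le A,\qquad\operatorname{rad}(t)\le R_m .$$

*Proof.* Write $v$ as a sum of $|v|$ signed basis wedges. Each is supported on at most three handles. If $m$ of them have the same support, lift their sum by a geodesic in some $G_I$ with $|I|=3$.

Otherwise there are at least $R_m/m$ distinct supports. By the Erdős–Rado lemma [ER], a sufficiently large family of sets of size at most 3 contains an arbitrarily large *sunflower*: sets consisting of a common core and pairwise disjoint nonempty petals.

So for large $R_m$, the pigeonhole principle gives $m$ summands $y\wedge z_1,\dots,y\wedge z_m$ of the following form. The factor $y$ is a fixed wedge of degree 0, 1 or 2 on the core. The $z_i$ are copies of one signed wedge on disjoint petals. After applying a braid, we may assume that the core and the petals are intervals.

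If $y$ has degree 0, the sum has a diagonal lift. Otherwise one of $y,z_i$ has degree 1 and the other has degree 2.

The mapping class group of a handle carries any signed basis vector of that handle to any other. A basis wedge of degree 2 is either some $\omega_j$, or has the form $f\omega_j-\omega_j$ for a transvection $f$ on two handles. Hence $\sum y\wedge z_i$ is a sum of at most two images of $\tau(t_m)$ or $\tau(t'_m)$. Each image is taken under a bounded product of braids and diagonal elements of finitely many types. Signs are absorbed in the factor of degree 1.

Let $t$ be the corresponding product of conjugates. By Lemma 4.3 and (4.1), $\rho(t)$ is bounded absolutely and $\operatorname{rad}(t)$ is bounded in terms of $m$. Enlarge $R_m$ if necessary. ∎

**Proof of Theorem B.** Fix $m\ge\max(4,A+2)$. Let $n\ge m+4$ and $R>R_m+2$. We use Lemma 2.1 to show $N(R)=N(R-1)$. The short closed words $c$ there have radius at most 2.

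If $|v|\le R-3$, choose $w_{v,c}$ geodesic. Then ${}^{w_{v,c}}c\in N(R-1)$.

Otherwise write $v=\tau(t)+v'$ as in Lemma 4.4. Let $w_{v,c}$ be a word of least radius for $t$, followed by a geodesic for $v'$. Its radius is less than $R$, and (4.1) gives
$$\operatorname{rad}({}^{w_{v,c}}c)\le|v'|+2+A\le|v|\le R-1.$$

Thus $K=N(R_0)$ for an absolute constant $R_0$. The finitely many remaining $n\ge4$ are covered by increasing $R_0$, since those groups are finitely generated.

Choose a geodesic $w_v$ for each $|v|\le R_0$. Then $K$ is generated by the words $w_vsw_{v+\tau(s)}^{-1}$ with $|v|,|v+\tau(s)|\le R_0$. These have length at most $2R_0+1$, so $K=H_D$ for $D=6R_0+3$. For $n\ge D$, each of the $\binom nD$ groups $K_I$ with $|I|=D$ is generated by the same finite number of separating twists. The closed case follows from the surjection $\mathcal K_n^1\to\mathcal K_n^0$.

Finally, $K=N(R_0)$ says that the preimage of the $\ell^1$-ball of radius $R_0$ is connected in the Cayley graph of $G$. By [EF, Theorem 2.16], the exponent vectors in their generating set may then be restricted to this ball. ∎

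## 5. Proof of Theorem C

Let $S$ be a finite generating set of $G$, and let $k=c+1\ge2$. Let $N$ be the preimage of the finite torsion subgroup of $G/\gamma_kG$, and put $Q=G/N$. It suffices to show that $N$ is finitely generated.

Write $|g|$ for word length in $Q$. Define radius and the subgroups $N(R)\subset N$ as in §2, using this length. As above, $N(R)$ is generated by words of length at most $2R+1$, so it is finitely generated.

Fix a finite presentation of $Q$ on $S$. We use two known facts about nilpotent groups.

**Fillings.** The isodiametric function of $Q$ is linear [GHR]. That is, a word of length $\ell$ that is trivial in $Q$ is freely equal to a product of conjugates ${}^wr^{\pm1}$ of relators, with each $w$ of length at most $C_0\ell$.

**Balls.** Let $\mathfrak a$ be the augmentation ideal of $\mathbb RQ$. By Jennings [Je], the Malcev Lie algebra of $Q$ embeds in $\mathbb RQ/\mathfrak a^{c+1}$, and the powers of $\mathfrak a$ induce its lower central series. Split the two filtrations compatibly, writing
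$$\mathbb RQ/\mathfrak a^{c+1}=\mathbb R\oplus A_1\oplus\dots\oplus A_c.$$
Choose norms on the $A_j$, scaled so that $\|x\|_\lambda=\sum_j\lambda^{-j}\|x_j\|$ is submultiplicative for all $\lambda\ge1$, with $\|1\|_\lambda=1$. There is a constant $C$ such that, for $u\in Q$ and $\lambda\ge1$,
$$|u|\le\lambda\ \Rightarrow\ \|u\|_\lambda\le C,\qquad\quad\|u-1\|_\lambda\le1\ \Rightarrow\ |u|\le C\lambda.\tag{5.1}$$
The first implication follows from $\|s\|_\lambda\le1+O(1/\lambda)$ for $s\in S^{\pm1}$. For the second, the degree $j$ component of $\log u$ is $O(\lambda^j)$, and such elements have word length $O(\lambda)$ by Guivarc'h [Gu].

**Lemma 5.1.** *For relators $r$ and words $w$ of length at most $\ell$, we have $\operatorname{rad}({}^wr)=o(\ell)$, uniformly in $w$.*

*Proof.* Choose $a\ge1$ bounding the lengths of the relators and of words for a finite generating set of $[G,G]$. Let $B\subset G$ be the ball of radius $a$.

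Fix $L\ge1$. For each $t$ of length at most $L$ and each $s\in S^{\pm1}$, write ${}^ts=[t,s]s$, and expand $[t,s]$ in the generators of $[G,G]$. The prefixes of the resulting $S$-words, together with the prefixes of the relators, form a finite set $\Delta_L\subset[G,G]B$. The point is that $B$ does not depend on $L$. Since $d\mapsto d-1$ is a homomorphism to $\mathfrak a/\mathfrak a^2$,
$$\|d-1\|_\lambda\le C_1/\lambda+C_L/\lambda^2\qquad(d\in\Delta_L),$$
where $C_1$ is independent of $L$.

Write $w=t_1\cdots t_m$, with $m=\lceil\ell/L\rceil$ and each $t_i$ of length at most $L$. Apply to $r$ the substitutions for $t_m,\dots,t_1$ in turn. This gives a word for ${}^wr$. By induction, each of its prefixes has the form
$$g={}^{t_1\cdots t_m}d_m\ \cdots\ {}^{t_1}d_1\cdot d_0,\qquad d_i\in\Delta_L .$$
Put $\lambda=mL$. By submultiplicativity and (5.1),
$$\|g-1\|_\lambda\le\exp\!\Big((m+1)C^2\big(C_1/\lambda+C_L/\lambda^2\big)\Big)-1.$$
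As $m\to\infty$, the right side tends to $\exp(C^2C_1/L)-1$.

Given $0<\eta<1$, choose $L$ so that this limit is less than $\eta^c$. For large $\ell$ we then have $\|g-1\|_{\eta\lambda}\le\eta^{-c}\|g-1\|_\lambda\le1$. By (5.1), $|g|\le C\eta(\ell+L)$. Since $\eta$ is arbitrary, the lemma follows. ∎

Each generator of $N(R)$ is a product of elements ${}^wr^{\pm1}$ with $w$ of length at most $C_0(2R+1)$. By Lemma 5.1, these lie in $N(R-1)$ once $R$ is large. So the chain $N(R)$ stabilizes, and $N$ is finitely generated.

Since $G/\gamma_kG$ is finitely generated and nilpotent, every subgroup containing $\gamma_kG$ is also finitely generated. For $G=\mathrm{IA}_n$ or $\mathcal I_n^b$ with $n\ge4$, the hypothesis holds by [EH, CEP]. ∎

## References

* [CEP] T. Church, M. Ershov, A. Putman, *On finite generation of the Johnson filtrations*, arXiv:1711.04779.
* [EF] M. Ershov, D. Franz, *Effective finite generation for $[\mathrm{IA}_n,\mathrm{IA}_n]$ and the Johnson kernel*, arXiv:2010.09673.
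* [EH] M. Ershov, S. He, *On finiteness properties of the Johnson filtrations*, arXiv:1703.04190.
* [ER] P. Erdős, R. Rado, *Intersection theorems for systems of sets*, J. London Math. Soc. 35 (1960).
* [FM] B. Farb, D. Margalit, *A Primer on Mapping Class Groups*, Princeton University Press, 2012.
* [FP] *Finiteness properties of fibre products over virtually nilpotent quotients*, arXiv:2609.08911.
* [GHR] S. Gersten, D. Holt, T. Riley, *Isoperimetric inequalities for nilpotent groups*, Geom. Funct. Anal. 13 (2003).
* [Gu] Y. Guivarc'h, *Croissance polynomiale et périodes des fonctions harmoniques*, Bull. Soc. Math. France 101 (1973).
* [Je] S. A. Jennings, *The group ring of a class of infinite nilpotent groups*, Canad. J. Math. 7 (1955).
* [J] D. Johnson, *The structure of the Torelli group I: a finite set of generators for $\mathcal I$*, Ann. of Math. 118 (1983).
* [MP] D. Minahan, A. Putman, *Calculating the second rational cohomology group of the Torelli group*, arXiv:2604.24733.
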